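\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}
\title{On the Frobenius traces of curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a converse to the Weil bound, up to an absolute constant $c>0$. If $g$ is large and the prime power $q$ is large in terms of $g$, then every integer within $cg\sqrt q$ of $q+1$ is the number of points of a curve of genus $g$ over $\F_q$. We also prove a statement that is uniform in all parameters: for every $q$ and every $N\ge0$, curves over $\F_q$ with exactly $N$ points exist in every genus $g\ge C\bigl(1+(N-q-1)^2/(q+N)\bigr)$, with $C$ absolute. The proofs rest on a class of covers of the line whose Frobenius traces add exactly under fibre products.

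\medskip
\noindent\textit{Keywords.} Curves, rational points, Frobenius traces, exceptional covers

\noindent\textit{2020 Mathematics subject classification.} Primary 11G20; Secondary 14G15, 14H30.
\end{abstract}

\section{Introduction}

Let $q$ be a power of a prime $p$. By a curve over $\F_q$ we always mean a smooth, projective, geometrically irreducible one. The integer
\[
\Tr(Y)=q+1-\#Y(\F_q)
\]
is, up to sign, the linear coefficient of the $L$-polynomial of the curve $Y$. If $Y$ has genus $g$, Weil's theorem gives $|\Tr(Y)|\le 2g\sqrt q$. We ask which of the integers allowed by this inequality actually occur.

\begin{definition}
We denote by $\mathcal{S}_g(\F_q)$ the set of traces of the curves of genus $g$ over $\F_q$.
\end{definition}

This set is known for $g=1$ by Deuring and Waterhouse \cite{Deu,Wat}, and for $g=2$ it can be read off from work of Howe--Nart--Ritzenthaler \cite{HNR}. For general $g$, it has been studied in two opposite regimes.
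\begin{enumerate}
\item Fix $g$ and let $q\to\infty$. By Katz--Sarnak \cite{KS}, the set $q^{-1/2}\mathcal S_g(\F_q)$ becomes dense in $[-2g,2g]$; see \cite{BHLR}. Ballini--Lombardo--Verzobio \cite{BLV} found the distribution of the traces modulo a fixed integer, and conjectured a product formula for the distribution of the traces themselves \cite[Conjecture 3.4]{BLV}. Their conjectural density is positive at every integer of $(-2g\sqrt q,2g\sqrt q)$, so one expects $\mathcal S_g(\F_q)$ to have essentially no gaps. Over prime fields, Ma--Yap \cite{MY} proved a version of the conjecture for $g=2$, and for $g=3$ after identifying $t$ with $-t$. They count abelian varieties, and this approach stops at $g=4$, where Jacobians become rare. Equidistribution theorems apply in every genus, but cannot single out one value of the trace.
\item Fix $q$ and let $g\to\infty$. Stichtenoth \cite{Sti} showed that each number of points occurs in all large genera. Building on \cite{EHK}, Anbar--Stichtenoth \cite{AS} showed that all numbers of points in an interval $[0,\alpha_qg-\beta_q]$ occur in genus $g$, where $\alpha_q,\beta_q>0$. By the Weil bound, this interval is empty when $g\le\sqrt q/2$.
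\end{enumerate}

Our first result says that, in the first regime, a fixed proportion of the Weil interval contains no gap at all.

\begin{theorem}\label{thm:fixed}
There are absolute constants $c>0$ and $g_0$ with the following property. For every $g\ge g_0$ and every prime power $q\ge q_0(g)$, the set $\mathcal S_g(\F_q)$ contains every integer $t$ with $|t|\le cg\sqrt q$.
\end{theorem}

The range is optimal apart from the value of $c$. Our second result assumes no relation between $q$ and $g$, and so covers the two regimes and everything between them.

\begin{theorem}\label{thm:uniform}
There is an absolute constant $C$ with the following property. Let $q$ be any prime power and $N\ge 0$ any integer. For every integer
\[
g\ge C\left(1+\frac{(N-q-1)^2}{q+N}\right)
\]
there is a curve of genus $g$ over $\F_q$ with exactly $N$ rational points.
\end{theorem}

Thus, once $g$ exceeds an absolute constant, every $N\geq0$ with $|N-q-1|\le c'(\sqrt{gq}+g)$ occurs in genus $g$ over every $\F_q$, with $c'>0$ absolute. For fixed $q$ this recovers the theorem of \cite{AS}.

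\begin{remark}
We do not prove the conjecture of \cite{BLV}: our curves are very special, and our constant $c$ is tiny, whereas one expects that any $c<2$ will do. As for Theorem \ref{thm:uniform}, a heuristic model with $q^{3g}$ curves and Gaussian tails predicts no gaps for $|t|\ll\sqrt{gq\log q}$ when $\log q\le g\le q/\log q$. Our range is within a factor $\sqrt{\log q}$ of this prediction.
\end{remark}

The proofs start from the following observation. A cover of $\PP^1$ may have exactly one rational point above each $x\in\PP^1(\F_q)$ outside a subset defined by a Chebotarev condition. If several covers have this property for pairwise disjoint subsets, then the trace of their fibre product is exactly the sum of their traces. We can therefore divide the problem among a bounded number of independent covers. One of them, which carries the large genus, approximates $t$ within $O(\sqrt q)$. Others, of bounded genus, reduce the error and adjust it modulo $2$, $3$ and $p$. What remains is the trace of an elliptic curve, which is our last cover. When the subset is empty one obtains the classical notion of an exceptional cover, see \cite{Fri,GTZ}, and we use such covers to adjust the genus.

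The paper is organised as follows. Section \ref{sec:add} contains the additivity of traces and the adjustment of the genus. In Section \ref{sec:ell} we construct the elliptic cover, and in Section \ref{sec:aff} all the others. We prove Theorem \ref{thm:uniform} in Section \ref{sec:uniform}. In Section \ref{sec:fixed} we compute a monodromy group and deduce Theorem \ref{thm:fixed}.

\subsection{Notation and classical results}

Implied constants are absolute unless we say otherwise. Let $Y$ be a curve with function field $K$. Let $G_K$ be the absolute Galois group of $K$, and let $\deg:G_K\to\widehat\Z$ record the action on $\overline{\F}_q$. Put $G_K^{(1)}=\deg^{-1}(1)$. A \emph{cover} $T\to Y$ is a finite separable morphism of curves. It corresponds to a finite $G_K$-set on which $\ker(\deg)$ acts transitively. We write $1+\varphi_T(\gamma)$ for the number of fixed points of $\gamma\in G_K$ on this set.

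The geometric points of $T$ above $y\in Y(\F_q)$ are the orbits of an inertia group at $y$. The number of rational ones is therefore the average of $1+\varphi_T$ over $D_y\cap G_K^{(1)}$, where $D_y$ is a decomposition group. Hence
\begin{equation}\label{eq:count}
\Tr(T)=\Tr(Y)-\sum_{y\in Y(\F_q)}\ \operatorname*{avg}_{\gamma\in D_y\cap G_K^{(1)}}\varphi_T(\gamma).
\end{equation}
This formula is exact at the ramified points too.

\section{Covers with disjoint supports}\label{sec:add}

\begin{definition}
The \emph{support} of a cover $T\to Y$ is the set of $\gamma\in G_K^{(1)}$ with $\varphi_T(\gamma)\ne0$.
\end{definition}

\begin{lemma}\label{lem:add}
Let $T_1,\dots,T_k$ be covers of $\PP^1$ with pairwise coprime degrees and pairwise disjoint supports. The normalisation $T$ of their fibre product is a curve, and
\[
\Tr(T)=\sum_i\Tr(T_i),\qquad g(T)\ll 1+\max_i g(T_i),
\]
where the implied constant depends only on the degrees.
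\end{lemma}
\begin{proof}
A product of transitive sets of pairwise coprime sizes is transitive, so $T$ is geometrically irreducible. We have $1+\varphi_T=\prod_i(1+\varphi_{T_i})$, and at each element of $G_K^{(1)}$ at most one $\varphi_{T_i}$ is non-zero. Thus $\varphi_T=\sum_i\varphi_{T_i}$ on $G_K^{(1)}$, and we apply \eqref{eq:count}. The genus bound follows by repeated use of Castelnuovo's inequality \cite[\S3.11]{StiB}.
\end{proof}

The next lemma is modelled on \cite[Proposition 1.4]{EHK}, where double covers are used to raise the genus without losing points. We need to keep the number of points unchanged.

\begin{lemma}\label{lem:genus}
There is an absolute constant $C_0$ such that $\mathcal S_g(\F_q)\subseteq\mathcal S_{g'}(\F_q)$ whenever $g'\ge C_0(g+1)$.
\end{lemma}
\begin{proof}
Let $Y$ have genus $g$, and let $k$ be at least a large absolute multiple of $g+1$. We construct covers of $Y$ with empty support, one of degree $4$ and genus $4g-3+3k$, and one of degree $3$ and genus $3g-2+2k$. By \eqref{eq:count} they have the same trace as $Y$. This suffices: a cover of the first kind gives a genus $O(g+1)$ with the parity of $g'$, and a further cover of the second kind gives $g'$.

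We first find suitable places. Fix a divisor $D_1$ of degree $1$ on $Y$, and let $r=q^e$ with $e\le3$. Pull back the Lang isogeny of $\operatorname{Jac}(Y)_{\F_r}$ along $P\mapsto P-D_1$. This gives an unramified cover of degree at most $(4r)^g$. A point $P\in Y(\F_{r^k})$ splits in it exactly when
\[
Q:=\sum_{i=0}^{k-1}\Frob_r^i(P)\sim kD_1 .
\]
By the Weil bound, at least $r^k/(4r)^g-O((g+1)r^{k/2})>ek$ such points $P$ have degree exactly $ek$ over $\F_q$. For $e=1$ we get two distinct, linearly equivalent places of degree $k$.

Our covers are generically torsors under a finite \'etale commutative group scheme $V/\F_q$ with $V(\F_q)=0$. An element of $G_K^{(1)}$ acts on such a torsor by an affine map whose linear part fixes no non-zero vector. It has exactly one fixed point, so the support is empty. Take $(e,\ell)=(3,2)$ for degree $4$, and $(e,\ell)=(2,3)$ for degree $3$.

Suppose $\ell=p$. Let $\Phi(y)=y(y^3+ay+b)$ with the cubic irreducible if $p=2$, and $\Phi(y)=y(y^2-a)$ with $a$ a non-square if $p=3$. This is a separable additive polynomial with no non-zero root in $\F_q$. Let $f$ be a function whose polar divisor is a place of degree $k$. The cover $\Phi(y)=f$ is totally ramified at $k$ geometric points, with different exponent $2(\deg\Phi-1)$, and is unramified elsewhere.

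Suppose $\ell=3$ and $q\equiv2\pmod 3$. Take $y^3=f$, where the divisor of $f$ is the difference of two distinct places of degree $k$.

In the remaining cases $\ell\ne p$, and the torus $\mathbb T=(\operatorname{Res}_{\F_{q^e}/\F_q}\mathbb G_m)/\mathbb G_m$ has no rational point of order $\ell$. A function $f\in K\F_{q^e}$ with divisor $Q-kD_1$ defines a point of $\mathbb T(K)$, and we take its fibre under multiplication by $\ell$. Geometrically we adjoin $\ell$-th roots of the functions $f^{(i)}/f$ for $0<i<e$, where $f^{(i)}$ are the conjugates of $f$. Their divisors are $Q^{(i)}-Q$, and the $e$ conjugates of $Q$ are reduced and disjoint. So the cover is geometrically irreducible, and it is ramified, with index $\ell$, at exactly $ek$ geometric points.

In each case the Riemann--Hurwitz formula gives the required genus.
\end{proof}

\section{Elliptic curves as triple covers}\label{sec:ell}

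From now on $K=\F_q(x)$. Let $\varepsilon:G_K\to\{\pm1\}$ be the character of the extension $u^2=x$ if $p$ is odd, and of $u^2+u=x$ if $p=2$. In this section we produce covers with prescribed trace and support in $\ker\varepsilon$.

\begin{proposition}\label{prop:ell}
There is a class $e_0\in\Z/6\Z$, depending on $q$ and prime to $p$ if $p\le3$, with the following property. Every integer $e\equiv e_0\pmod 6$ with $p\nmid e$ and $|e|\le\sqrt q$ is the trace of a cover of $\PP^1$ of degree $3$ and genus $1$ whose support lies in $\ker\varepsilon$.
\end{proposition}
\begin{proof}
An odd permutation of three letters has exactly one fixed point. It is thus enough to find a triple cover of genus $1$ and trace $e$ whose sign character is $\varepsilon$, for some choice of the coordinate $x$.

Take $e_0\equiv q+1\pmod3$. Take $e_0$ even if $p\ge5$ and $q\equiv1\pmod4$, and odd otherwise. By \cite[Theorems 4.1 and 4.2]{Wat} there is an ordinary elliptic curve $E$ of trace $e$ whose endomorphism ring is $\Z[\varpi]$, where $\varpi$ is the Frobenius. Since $e^2-4q<-3$, we have $j(E)\ne0$. Since $E$ has a rational point of order $3$, it has a model
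\[
E_b:\ Y^2+XY+bY=X^3,\qquad \Delta=b^3(1-27b)\ne0 .
\]
The function $Y$ defines a triple cover, with equation $X^3-YX-Y(Y+b)=0$. The discriminant of this cubic in $X$ is $Y^2R(Y)$, where $R(Y)=4Y-27(Y+b)^2$.

If $p=3$ we take $x=Y$. If $p=2$, the quadratic resolvent of the cubic is $w^2+w=Y/(Y+b)^2+1$. Modulo elements of the form $v^2+v$, the right-hand side equals $(1+\sqrt b)/(Y+b)+1$. This function has degree $1$ because $b\ne1$, and we take it as $x$.

Let $p\ge5$, and let $\chi$ be the quadratic character of $\F_q$. The sign character is ramified exactly at the two roots of $R$, which has discriminant $16(1-27b)$. If these roots are rational, the sign character is $\varepsilon$ in a suitable coordinate. Otherwise, consider the involution $P\mapsto(0,0)-P$ of $E_b$. It sends $Y$ to $b^2/Y$, so it exchanges the roots of $R$, and it acts as $-1$ on $H^1$. Twisting the cover $E_b\to\PP^1$ by this involution makes the roots rational and changes the sign of the trace. In both cases we obtain a suitable cover of trace $\chi(1-27b)e$.

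To correct the sign we use an isogeny. Put $b'=1/27-b$. By V\'elu's formulas, the quotient of $E_b$ by $\langle(0,0)\rangle$ is $Y^2+XY+bY=X^3-5bX-b-7b^2$. Its invariants are
\[
c_4=1+216b=9c_4(E_{b'}),\qquad c_6=-1+540b+5832b^2=-27c_6(E_{b'}).
\]
Hence $\Tr(E_{b'})=\chi(-3)e$. The previous construction, applied to $E_{b'}$, gives a suitable cover of trace $\chi(27b)\chi(-3)e=\chi(-b)e$. The product of our two signs is $\chi(-\Delta)$, so it remains to check that $\chi(-\Delta)=-1$.

If $q\equiv3\pmod4$, then $\#E(\F_q)$ is odd, so $\Delta$ is a square. If $q\equiv1\pmod 4$, then $\#E(\F_q)$ is even and $(\varpi-1)/2$ is not an endomorphism. So $E$ has exactly one rational point of order $2$, and $\Delta$ is a non-square. In both cases $-\Delta$ is a non-square.
\end{proof}

\section{Affine covers with small support}\label{sec:aff}

In this section we cut the complement of $\ker\varepsilon$ in $G_K^{(1)}$ into many pieces, and construct a large family of covers supported in each piece.

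For each prime $r\ne p$ we fix a character $\psi_r:G_K\to\Z/r\Z$ that is totally ramified at one place, of degree $d$ with $2\le d\le r$, and is unramified elsewhere. It exists by class field theory. Indeed, the ray class field of a place of degree $d$ in which $\infty$ splits has group $\F_{q^d}^\times/\F_q^\times$. The order of this group is divisible by $r$ if we take $d=r$ when $q\equiv 1\pmod r$, and $d$ equal to the order of $q$ modulo $r$ otherwise. For $v\in\PP^1(\F_q)$ we write $\psi_r(v)$ for the value of $\psi_r$ on the Frobenius at $v$. By the Weil bound each value is taken $q/r+O_r(\sqrt q)$ times.

Put $m=53$, unless $p\in\{53,107\}$, in which case put $m=83$. Let $M=2m$. Then $m$ and $M+1$ are primes different from $p$. Consider
\[
\eta=(\varepsilon,\psi_m):G_K\to H:=\{\pm1\}\times\Z/m\Z .
\]
The group $H$ is cyclic of order $M$, and $\eta$ is already surjective on $\ker(\deg)$.

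\begin{definition}
Let $\alpha\in H$ and let $\ell\ne p$ be a prime with $\ell\equiv1\pmod M$. We denote by $\cT_{\alpha,\ell}(h)$ the set of traces of the covers of $\PP^1$ of degree $\ell$ and genus at most $h$ whose support lies in $\eta^{-1}(\alpha)$.
\end{definition}

In the rest of this section we fix $\alpha$ and $\ell$, and write $\cT(h)=\cT_{\alpha,\ell}(h)$. All constants may depend on $\ell$, but not on $q$, and $q$ is assumed large in terms of $\ell$.

\begin{proposition}\label{prop:aff}
The following hold.
\begin{enumerate}
\item There are $c_1,C_1>0$ such that every real $y$ with $|y|\le c_1q$ is within $C_1\sqrt q$ of an element of $\cT(C_1(1+y^2/q))$.
\item For all $\Lambda,\delta>0$ there are $h,q_1$ such that, if $q\ge q_1$, every real $y$ with $|y|\le\Lambda\sqrt q$ is within $\delta\sqrt q$ of an element of $\cT(h)$.
\item For all $\delta>0$ there are $h,q_1$ such that, if $q\ge q_1$ and $\lambda\ne\ell$ is any prime, there exist $\tau,\tau'\in\cT(h)$ with $|\tau-\tau'|\le\delta\sqrt q$ and $\tau\not\equiv\tau'\pmod\lambda$.
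\end{enumerate}
\end{proposition}

Note that $\lambda=p$ is allowed in (3).

\subsection{Construction of the covers}\label{sec:constr}

Identify $H$ with a subgroup of $\F_\ell^\times$, and define $\theta:G_K\to\F_\ell^\times$ by $\theta(\gamma)=\eta(\gamma)\alpha^{-\deg\gamma}$. Its kernel corresponds to a Galois cover $B\to\PP^1$ with group $H$ and genus $O(1)$. Let $K'=\F_q(B)$. The number of free $H$-orbits in $B(\F_q)$ is $z=q/M+O(\sqrt q)$, and the other orbits contain $O(1)$ points.

Write $\psi=\psi_\ell$, and let $\beta\in\F_{q^d}$ be a geometric branch point of $\psi$. Choose $Q\in B(\F_{q^d})$, unramified over $\PP^1$, whose image in $\PP^1$ has degree $d$. The points $\sigma Q$, for $\sigma\in H$, define $M$ distinct places of degree $d$. We call $f\in K'$ \emph{admissible} if $f-\beta$ agrees to first order at $Q$ with a fixed uniformiser, and $f(\sigma Q)=0$ for all $\sigma\ne1$. This prescribes $f$ modulo the divisor $Z=2[Q]+\sum_{\sigma\ne1}[\sigma Q]$.

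An admissible $f$ is a morphism $B\to\PP^1$, and gives a class $f^*\psi\in H^1(K',\F_\ell)$. Let $\xi_f$ be a cocycle representing its corestriction to $H^1(K,\F_\ell(\theta))$. We have
\[
\xi_f|_{G_{K'}}=\sum_{\sigma\in H}u_\sigma\,(f\circ\sigma)^*\psi ,
\]
where $\sigma\mapsto u_\sigma$ is an injective homomorphism $H\to\F_\ell^\times$. This character is ramified at $Q$, because only the term $\sigma=1$ is ramified there. It is unramified at every $P\in B(\F_q)$, since $\psi$ has no rational branch point. Its value on the Frobenius at $P$ is
\[
\xi_f(P)=\sum_{\sigma\in H}u_\sigma\,\psi(f(\sigma P)).
\]
As $\xi_f(\sigma P)=u_\sigma^{-1}\xi_f(P)$, the vanishing of $\xi_f(P)$ depends only on the orbit of $P$, and it holds if the orbit is not free.

Let $T_f\to\PP^1$ be defined by the action $v\mapsto\theta(\gamma)v+\xi_f(\gamma)$ of $G_K$ on $\F_\ell$. Inertia at $Q$ acts transitively, so $T_f$ is a curve. It is dominated by a tame cyclic cover of $B$ of degree $\ell$ with at most $Md\deg f$ branch points, so $g(T_f)\ll\deg f$.

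If $\theta(\gamma)\ne1$, then $\varphi_{T_f}(\gamma)=0$. Hence the support of $T_f$ lies in $\eta^{-1}(\alpha)$. Moreover, $M\varphi_{T_f}$ is induced from the character $\ell\cdot\mathbf 1_{\xi_f=0}-1$ of $G_{K'}$. Since Artin $L$-functions are invariant under induction, \eqref{eq:count} gives
\begin{equation}\label{eq:trace}
\Tr(T_f)=-\frac1M\sum_{P\in B(\F_q)}\bigl(\ell\cdot\mathbf 1_{\xi_f(P)=0}-1\bigr)=\kappa-\ell X(f).
\end{equation}
Here $X(f)$ is the number of free orbits on which $\xi_f$ vanishes, and $\kappa=z+O(1)$ does not depend on $f$.

Fix a place $D$ of $B$ of degree $2$ outside $Z$. For $n\ge n_0:=\deg Z+2g(B)$, let $A_n$ be the affine space of admissible functions in the Riemann--Roch space $L(nD)$. By Riemann--Roch, the values of a random $f\in A_n$ at any $n$ or fewer distinct rational points are independent and uniform in $\F_q$. Therefore \emph{the moments of $X(f)$ of order at most $n/M$ are those of the binomial law with parameters $z$ and $\pi$}. Here $\pi$ is the probability that $\sum_\sigma u_\sigma\psi(v_\sigma)=0$ for independent uniform $v_\sigma\in\F_q$. By Fourier expansion on $\F_\ell$, we have $\pi=1/\ell+O(q^{-M/2})$. We normalise by putting
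\begin{equation}\label{eq:W}
W=\frac{X(f)-z\pi}{\sqrt{z\pi(1-\pi)}},\qquad\text{so that}\qquad \Tr(T_f)=-sW+O(1),\quad s\sim\sqrt{\frac{(\ell-1)q}{M}} .
\end{equation}

\subsection{Approximating a given trace}

Krawtchouk polynomials are a standard tool for locating the weights of a code with large dual distance, see \cite{Tie}. We need the following version.

\begin{lemma}\label{lem:kraw}
There is $c_2>0$ such that the following holds. Let $J$ be an integer with $1\le J\le c_2z$, let $n\ge\max(n_0,4MJ)$, and let $|w|\le\sqrt J$. Then $|W-w|\ll1$ for some $f\in A_n$.
\end{lemma}
\begin{proof}
Let $\mathsf K_0,\dots,\mathsf K_z$ be the orthonormal polynomials of the normalised binomial law. They satisfy
\[
W\mathsf K_j=a_{j+1}\mathsf K_{j+1}+b_j\mathsf K_j+a_j\mathsf K_{j-1},\qquad a_j=\sqrt{\frac{j(z-j+1)}z},\quad b_j=\frac{j(1-2\pi)}{\sqrt{z\pi(1-\pi)}} .
\]
If $c_2$ is small, then $a_J\ge\frac34\sqrt J$ and $|b_J|\le\frac12\sqrt J$. So $w=b_J+2a_J\cos\vartheta$ for some real $\vartheta$. Let $J_1=\lfloor\sqrt J\rfloor$, and put
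\[
\omega_j=\max\left(0,1-\frac{|j-J|}{J_1}\right),\qquad R=\sum_j\omega_je^{ij\vartheta}\mathsf K_j .
\]
The coefficient of $\mathsf K_j$ in $(W-w)R$ vanishes unless $|j-J|\le J_1$. In that range it is $e^{ij\vartheta}$ times
\[
a_j\omega_{j-1}e^{-i\vartheta}+(b_j-w)\omega_j+a_{j+1}\omega_{j+1}e^{i\vartheta}.
\]
Replacing $a_j,a_{j+1}$ by $a_J$, $b_j$ by $b_J$, and $\omega_{j\pm1}$ by $\omega_j$ changes this expression by $O(1)$ and makes it zero. Hence, for the binomial law,
\[
\mathbb E\,|(W-w)R|^2\ll J_1\ll\sum_j\omega_j^2=\mathbb E\,|R|^2 .
\]
Both expectations involve only moments of order at most $4J$. They are therefore the same for $f\in A_n$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:aff}, parts (1) and (2)]
For (1), apply Lemma \ref{lem:kraw} with $w=-y/s$, $J=\lceil w^2\rceil+1$ and $n=\max(n_0,4MJ)$. Then use \eqref{eq:W} and $g(T_f)\ll n$.

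For (2), let both $n$ and $q$ tend to infinity, in any way. Every moment of $W$ tends to the corresponding moment of the standard Gaussian law, so $W$ converges to that law in distribution. Since this law gives positive mass to every interval, there are $n$ and $q_1$, depending on $\Lambda$ and $\delta$, such that the traces of the $T_f$ with $f\in A_n$ have the required property for all $q\ge q_1$.
\end{proof}

\subsection{The traces are not constant modulo a prime}

\begin{proof}[Proof of Proposition \ref{prop:aff}, part (3)]
We first show that $X(f)$ is not constant modulo $\lambda$ on the admissible functions of degree $O(1)$. Take $n=n_0+2M$. Fix a free orbit $\Omega\subseteq B(\F_q)$ and a point $P\in\Omega$. As $\psi$ takes all values on $\F_q$, we can choose $f_0\in A_n$ with
\[
\xi_{f_0}(P)=0\qquad\text{and}\qquad\psi(f_0(P))\ne\psi(\infty).
\]

Suppose $\lambda\ne p$. Choose also $f_1\in A_n$ with $\xi_{f_1}(P)\ne0$, and let $A^{(i)}$ be the set of $f\in A_n$ that agree with $f_i$ on $\Omega$. These two sets have the same cardinality $q^a$. On both of them, the values of $f$ on any other orbit are uniformly distributed. So
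\[
\sum_{f\in A^{(0)}}X(f)-\sum_{f\in A^{(1)}}X(f)=q^a ,
\]
and $X$ is not constant modulo $\lambda$.

Suppose $\lambda=p$. Let $D'=nD-Z-\sum_{\sigma\ne1}[\sigma P]$, which is a non-special divisor. Let $V$ be a complement of $L(D')$ in $L(D'+(M+1)[P])$, so that $\dim V=M+1$. For $v\in V$ the function $f_0+v$ is admissible, and agrees with $f_0$ on $\Omega\setminus\{P\}$. If $v\ne0$, then $f_0+v$ has a pole at $P$, and so $\xi_{f_0+v}(P)\ne0$. Thus $\Omega$ contributes exactly $1$ to $\sum_{v\in V}X(f_0+v)$. For any other free orbit, evaluation is a linear map $V\to\F_q^M$, whose fibres have cardinality divisible by $q$. Hence
\[
\sum_{v\in V}X(f_0+v)\equiv1\pmod q ,
\]
and $X$ is not constant modulo $p$.

By \eqref{eq:trace}, and since $\lambda\ne\ell$, we have found two elements of $\cT(O(1))$ that differ modulo $\lambda$. They are $O(\sqrt q)$ by the Weil bound. By part (2) they can be joined by a sequence in $\cT(h)$ with steps of size at most $\delta\sqrt q$. One of the steps is not divisible by $\lambda$.
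\end{proof}

\section{Proof of Theorem \ref{thm:uniform}}\label{sec:uniform}

Put $\alpha_i=(-1,i)\in H$ for $0\le i\le47$. Let $\ell_0=M+1$, and let $\ell_1<\dots<\ell_{47}$ be the next primes congruent to $1$ modulo $M$ and different from $p$. Write $\cT_i=\cT_{\alpha_i,\ell_i}$. The $\ell_i$ are bounded, so the constants of Section \ref{sec:aff} are now absolute. The following statement turns an approximation into an equality, and is common to the proofs of both theorems.

\begin{proposition}\label{prop:exact}
Let $\Lambda>0$, and let $q$ be large in terms of $\Lambda$. If an integer $t$ is within $\Lambda\sqrt q$ of some $\tau_0\in\cT_0(h)$, then $t$ is the trace of a curve of genus $O_\Lambda(1+h)$.
\end{proposition}
\begin{proof}
For $1\le i\le46$, Proposition \ref{prop:aff}(3) gives elements $\tau_i$ and $\tau_i+\delta_i$ of $\cT_i(O(1))$ such that $|\delta_i|\le\sqrt q/100$ and
\[
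3\nmid\delta_i\quad(i=1,2),\qquad 2\nmid\delta_i\quad(3\le i\le9),\qquad p\nmid\delta_i\quad(10\le i\le46).
\]
We have $t-\sum_{i=0}^{46}\tau_i=O_\Lambda(\sqrt q)$. By Proposition \ref{prop:aff}(2) there is $\tau_{47}\in\cT_{47}(O_\Lambda(1))$ such that $e'=t-\sum_{i=0}^{47}\tau_i$ satisfies $|e'|\le\sqrt q/2$.

For every $I\subseteq\{1,\dots,46\}$, the integer $e=e'-\sum_{i\in I}\delta_i$ satisfies $|e|\le\sqrt q$. We choose $I$ in three steps, so that $e$ also satisfies the other conditions of Proposition \ref{prop:ell}.
\begin{enumerate}
\item The subset sums of $\delta_1,\delta_2$ cover $\Z/3\Z$. So we can arrange that $e\equiv e_0\pmod3$.
\item Three of $\delta_3,\dots,\delta_9$ are congruent modulo $3$, and their sum is $3$ modulo $6$. So we can arrange that $e\equiv e_0\pmod6$. If $p\le3$, this implies $p\nmid e$.
\item Let $p\ge5$. Seven of $\delta_{10},\dots,\delta_{46}$ are congruent modulo $6$, and the sum of any six of these is divisible by $6$. If all such sums were divisible by $p$, the seven numbers would be congruent modulo $p$, and $p$ would divide six times each of them. This is false. Using one such sum if necessary, we obtain $p\nmid e$.
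\end{enumerate}
Now take the triple cover of trace $e$, the covers of traces $\tau_i+\delta_i$ for $i\in I$, and the covers of traces $\tau_i$ for the other $i\in\{0,\dots,47\}$. Their degrees are distinct primes, and their supports lie in the disjoint sets $\ker\varepsilon$ and $\eta^{-1}(\alpha_i)$. Their traces add up to $t$, so Lemma \ref{lem:add} gives the result.
\end{proof}

When $N$ is far from $q$ we can afford to prescribe every fibre of a double cover. This is the classical approach, compare \cite{Sti,AS}; we include the argument in order to have an absolute constant.

\begin{lemma}\label{lem:far}
For every $q$ and $N\ge0$ there is a curve over $\F_q$ of genus $O(q+N)$ with exactly $N$ points.
\end{lemma}
\begin{proof}
By a construction of Serre \cite[\S3.2 and Appendix]{EHK}, there is an infinite tower $\dots\to Y_1\to Y_0$ of unramified double covers, with $g(Y_0)\ll\log q$, in which $\gg(\log q)^2$ rational points of $Y_0$ split completely. In particular $g(Y_j)\ll\#Y_j(\F_q)$. Let $Y$ be the first curve of the tower with at least $N$ points. Then $\#Y(\F_q)\le\max(\#Y_0(\F_q),2N)$, so both $\#Y(\F_q)$ and $g(Y)$ are $O(q+N)$.

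Choose $N$ rational points of $Y$, and a place $R$ whose degree is a large absolute multiple of $q+N$. If $p$ is odd, Riemann--Roch gives a non-constant $f\in L(R)$ with simple zeros at the chosen points and non-square values at the other rational points. We take the cover $y^2=f$. If $p=2$, there is likewise an $f$ with simple poles at $R$ and at the chosen points, no other poles, and values of absolute trace $1$ at the other rational points. We take $y^2+y=f$. In both cases the cover is ramified at $R$, so it is a curve. It has exactly $N$ points and genus $O(q+N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Let $t=q+1-N$. By Lemma \ref{lem:genus} it suffices to find one curve of trace $t$ and genus $O(1+t^2/(q+N))$. Let $c_1\le1$ and $C_1$ be the constants of Proposition \ref{prop:aff}(1) for $\ell=\ell_0$.

Suppose that $|t|\le c_1q$ and that $q$ exceeds a suitable absolute constant. Proposition \ref{prop:aff}(1), followed by Proposition \ref{prop:exact} with $\Lambda=C_1$, gives a curve of trace $t$ and genus $O(1+t^2/q)$. This is enough because $N\ll q$.

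In all other cases $q+N\ll1+|t|$, and hence $q+N\ll1+t^2/(q+N)$. We conclude by Lemma \ref{lem:far}.
\end{proof}

\section{Proof of Theorem \ref{thm:fixed}}\label{sec:fixed}

The first $n/M$ moments only detect traces of size $O(\sqrt{nq})$ in the family $A_n$. In this section we show that, for $q$ large in terms of $n$, the traces spread over an interval of length $\gg n\sqrt q$. We follow Katz's method of computing monodromy groups from moments \cite{KaM}. We use the following case of Larsen's conjecture, whose proof relies on the classification of finite simple groups.

\begin{theorem}[{Guralnick--Tiep \cite[Theorem 1.4]{GT}}]\label{thm:GT}
Let $V$ be a complex vector space with $\dim V>6$, let $\Gamma$ be $\operatorname{O}(V)$ or $\operatorname{Sp}(V)$, and let $G\subseteq\Gamma$ be a closed subgroup with reductive identity component. If $G$ and $\Gamma$ have the same invariants in $V^{\otimes8}$, then $G\supseteq[\Gamma,\Gamma]$.
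\end{theorem}

\begin{proposition}\label{prop:linear}
There is an absolute constant $C_2$ with the following property. Let $\Lambda>0$ and let $q$ be large in terms of $\Lambda$. Every real $y$ with $|y|\le\Lambda\sqrt q$ is within $\sqrt q$ of an element of $\cT_0(C_2(1+\Lambda))$.
\end{proposition}
\begin{proof}
We use the notation of \S\ref{sec:constr} with $\alpha=\alpha_0$ and $\ell=M+1$, so that $H=\F_\ell^\times$. Let $n$ exceed a large absolute constant. We regard $A=A_n$ as an affine space over $\F_q$, of dimension $a$.

\smallskip
\emph{Step 1: the sheaf.} Let $B^\circ$ be obtained from $B$ by removing the points ramified over $\PP^1$ and the $H$-orbits of $D$ and $Z$. Fix a prime $\lambda\ne p$, an isomorphism $\overline{\mathbb Q}_\lambda\cong\mathbb C$, and a primitive $\ell$-th root of unity $\zeta$. Let $\mathcal L$ be the rank one sheaf on $\mathbb A^1$ with trace function $\zeta^\psi$, extended by zero at the branch points. On $A\times B^\circ$ put
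\[
\cK=\bigotimes_{\sigma\in H}\operatorname{ev}_\sigma^*\mathcal L^{\otimes u_\sigma},\qquad\operatorname{ev}_\sigma(f,P)=f(\sigma P).
\]
On each geometric fibre $\{f\}\times B^\circ$, this is the extension by zero of a rank one lisse sheaf, which is non-trivial because it is ramified at $Q$. So only its $H^1_c$ can be non-zero, and this has dimension $O(n)$ by the Euler--Poincar\'e formula. Let $\cG=R^1\mathrm{pr}_{A!}\cK(1/2)$. By \cite{Del} it is mixed of integer weights $\le0$. For a power $r$ of $q$, its trace at $f\in A(\F_r)$ is
\[
S_r(f)=-r^{-1/2}\sum_{P\in B^\circ(\F_r)}\tr(\Frob_r\mid\cK_{(f,P)}).
\]
Each $H$-orbit contributes $\ell-1$, $-1$ or $0$ to the sum. Thus $S_r(f)$ is real, and \eqref{eq:trace} gives
\begin{equation}\label{eq:S}
\Tr(T_f)=\sqrt q\,S_q(f)+O(1).
\end{equation}

Let $\cF$ be the weight $0$ quotient of $\cG$ on a dense open set where $\cG$ is lisse. Let $\rho\ll n$ be its rank, $V$ its generic stalk, and $G$ its geometric monodromy group. By \cite[\S3.4]{Del} the action of $G$ on $V$ is semisimple. The trace formula and Deligne's bounds give
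\begin{equation}\label{eq:mom}
r^{-a}\sum_{f\in A(\F_r)}S_r(f)^k=\tr\bigl(\Frob_r\mid(V^{\otimes k})^G\bigr)+O_{n,k}(r^{-1/2}).
\end{equation}
Indeed, the main term is the contribution of the part of weight $2a$ of $H_c^{2a}(A,\cG^{\otimes k})$. All the other Frobenius eigenvalues have weight at most $2a-1$.

We check that the number of these eigenvalues is bounded independently of $q$. By the K\"unneth formula, it is the total Betti number of the product of $k$ copies of $\cK$ on $A\times(B^\circ)^k$. Geometrically, $\mathcal L$ is the Kummer sheaf of a polynomial of bounded degree. Embed $B^\circ$ in an affine space using $L(n\Delta)$, where $\Delta=B\setminus B^\circ$. The image is cut out by quadrics, and each $\operatorname{ev}_\sigma$ is given by a polynomial of degree at most $2$. Our cohomology is therefore a direct summand of the compactly supported cohomology of an affine variety defined by $O_{n,k}(1)$ equations of degree $O_{n,k}(1)$ in $O_{n,k}(1)$ variables. The Betti numbers of such varieties are bounded uniformly in the characteristic \cite{KaB}.

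\smallskip
\emph{Step 2: the monodromy group.} Fix $q$ and let $r\to\infty$. The values of $f\in A(\F_r)$ at any $n$ distinct points of $B^\circ(\F_r)$ are independent and uniform. There are $(1+o(1))r/M$ orbits. The contribution of each is bounded, has mean $O(r^{-M/2})$, and has variance $M+o(1)$. So for $k\le n/M$ the left-hand side of \eqref{eq:mom} tends to the Gaussian moment $\mu_k$, which is the number of pairings of $k$ objects. The eigenvalues of Frobenius on $(V^{\otimes k})^G$ have absolute value $1$, so suitable large powers of them are simultaneously close to $1$. It follows that
\begin{equation}\label{eq:inv}
\dim(V^{\otimes k})^G=\mu_k\qquad(k\le n/M).
\end{equation}

The local characteristic polynomials of $\cG$ are real, hence so are those of $\cF$. By Chebotarev's theorem, the semisimplification of $\cF$ is self-dual. Since $\mu_2=1$, the sheaf $\cF$ is geometrically irreducible. Thus its arithmetic monodromy group lies in a group $\Gamma$ equal to $\operatorname{O}(V)$ or $\operatorname{Sp}(V)$. From \eqref{eq:inv} we get $\mu_k\le\rho^k$ for $k\le n/M$, so $\rho\ge8$ if $n$ is large. Then $\dim(V^{\otimes8})^\Gamma=\mu_8$. By Theorem \ref{thm:GT}, the group $G$ is one of $\operatorname{SO}(V)$, $\operatorname{O}(V)$, $\operatorname{Sp}(V)$.

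We claim that $2\rho+2>n/M$. The invariants of $\Gamma$ in $V^{\otimes k}$ are spanned by the tensors attached to pairings \cite{Wey}. For $k=2\rho+2$ these are linearly dependent, because a Gram determinant of size $\rho+1$ vanishes. So if $G=\Gamma$, the equality in \eqref{eq:inv} fails for $k=2\rho+2$. If $G=\operatorname{SO}(V)$ it fails for $k=\rho$, where the pairings are independent and the determinant is an additional invariant. This proves the claim.

\smallskip
\emph{Step 3: conclusion.} Choose $n\ll1+\Lambda$ so large that the claim gives $\rho-2\ge\Lambda$. Now take $r=q$ in \eqref{eq:mom}. The Frobenius elements at points of degree $1$ lie in one coset of $G$ in $\Gamma$. The main term of \eqref{eq:mom} is the $k$-th moment of the trace on the compact form of this coset, with its Haar measure. This compact form is one of
\[
\operatorname{USp}(\rho),\qquad\operatorname{SO}(\rho),\qquad\operatorname{O}(\rho)\setminus\operatorname{SO}(\rho),\qquad\operatorname{O}(\rho).
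\]
For given $n$ this leaves finitely many possible laws of the trace, and the support of each contains $[2-\rho,\rho-2]$. These laws, and that of $S_q$, are supported in an interval depending only on $n$. By \eqref{eq:mom} and polynomial approximation, for $q$ large in terms of $n$ every point of $[-\Lambda,\Lambda]$ is within $1/2$ of a value of $S_q$. We conclude by \eqref{eq:S} and the bound $g(T_f)\ll n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $c>0$, let $|t|\le cg\sqrt q$, and let $q$ be large in terms of $c$ and $g$. By Proposition \ref{prop:linear}, the integer $t$ is within $\sqrt q$ of an element of $\cT_0(C_2(1+cg))$. Apply Proposition \ref{prop:exact} with $\Lambda=1$, and then Lemma \ref{lem:genus}. We find that $t\in\mathcal S_{g'}(\F_q)$ for every $g'\ge C_3(1+cg)$, where $C_3$ is absolute. With $c=1/(2C_3)$ and $g\ge g_0:=2C_3$, we may take $g'=g$.
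\end{proof}

\end{document}
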